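# Special directions, small weight codewords and balanced lines beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be a large prime. We prove that a set of $rp$ points in $\mathbb F_p^2$ has at least $p^{1-o(1)}$ special directions, unless it is a union of parallel lines or is affinely equivalent to the Kiss–Somlai triangle or its complement. The previous bound, uniform in $r$, had order $\sqrt p/\log p$. The main tool is a Mordell-type estimate for exponential sums of arbitrary polynomials of degree up to $p/\log^2p$. We also prove that every codeword of weight $w\le 2p^2/9$ in the code of $\mathrm{PG}(2,p)$ is supported on $O(w/p)$ lines, which was known for $w=O(p^{3/2})$. Finally, in Erdős's problem on balanced lines, we describe all colourings with at most $\varepsilon p^2/\min(r,\sqrt p)$ unbalanced lines.

## 1. Introduction

Throughout, $p$ is an odd prime, logarithms are natural, and $e_p(t)=e^{2\pi it/p}$. "Large" means larger than an absolute constant.

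Colour the points of $\mathrm{PG}(2,p)$ red and blue, and call a line *balanced* if it has exactly $r$ red points. Following a question of Erdős, Blokhuis, Markó, Szőnyi and Weiner [BMSW] asked for the structure of colourings with few unbalanced lines. Their work rests on two further problems, concerning special directions and small weight codewords. The results known uniformly in $r$ reach at most about $\sqrt p$ directions or pencils. We extend both to an essentially optimal range and then return to colourings.

### Special directions

Let $S\subseteq\mathbb F_p^2$ have $rp$ points. A direction is *special* if some line in that direction does not contain exactly $r$ points of $S$. For $r=1$, the Rédei–Megyesi theorem [R] says that $S$ is a line or has at least $(p+3)/2$ special directions, and this is sharp.

Ghidelli [G] proved the lower bound $(p+r+2)/(r+1)$ for sets that are not unions of parallel lines. He asked whether $(p+3)/2$ holds for all $r$. Kiss and Somlai [KS] found the exception
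$$T=\{(x,y):0\le y<x\le p-1\},$$
which has exactly three special directions. They proved the following.

* **(KS1)** A set with at most three special directions is a union of parallel lines, or an affine image of $T$ or of its complement.
* **(KS2)** If $S$ has $k\ge2$ special directions and $\theta$ is a nonzero linear form, then $t\mapsto|S\cap\{\theta=t\}|$ agrees modulo $p$ with a polynomial of degree at most $k-2$.

The best result uniform in $r$ is due to Ghidelli, Kiss and Somlai [GKS].

* **(GKS)** No set has exactly $k$ special directions if $4\le k\le \sqrt p/(8(2+\log p))$.

We show that, apart from $T$, Rédei's theorem holds for every $r$ with the correct exponent.

**Theorem 1.** *Let $p$ be large, and let $S\subseteq\mathbb F_p^2$ have $rp$ points and $k$ special directions. Suppose that $S$ is not a union of parallel lines, nor an affine image of $T$ or of its complement. Then*
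$$k\ge p\exp\big(-40\sqrt{\log p}\big).$$
*If $r\le p/\log^2p$, then also*
$$k\ge\frac{p-1}2\Big(1-\frac{\log r+2\log\log p}{\log p}\Big).$$

Thus $k$ is linear in $p$ when $r\le p^{1-\eta}$ for a fixed $\eta>0$. For $r=p^{o(1)}$ we get $k\ge(\frac12-o(1))p$, an asymptotically affirmative answer to Ghidelli's question.

### Exponential sums

For $f\in\mathbb F_p[X]$ put $\beta(f)=p^{-1}\sum_xe_p(f(x))$. If $f$ has degree $1\le d<p$, Weil's bound [W] gives $|\beta(f)|\le(d-1)/\sqrt p$. It is trivial for $d\ge\sqrt p+1$, and this is the barrier in [GKS].

Beyond that point there are strong estimates for sparse polynomials [B], but only weak ones in general; see [CPR] and [CKOSW, §5]. The fact that $f$ takes each value at most $d$ times gives $1-|\beta(f)|\gg d^{-2}$. Theorem 1 needs $1-|\beta(f)|\ge C/d$ with $C$ large. I know of no earlier result giving this for arbitrary $f$ with $d>\sqrt p$.

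**Theorem 2.** *Let $p$ be large and let $f\in\mathbb F_p[X]$ have degree $1\le d\le p/\log^2p$. Then*
$$|\beta(f)|\le\exp\Big(-\frac{\log^2(p/d)}{150\,d\log p}\Big).$$

For fixed $\eta>0$ and $d\le p^{1-\eta}$, the sum is therefore at most $p^{1-\eta^2/(150d)}$ once $p$ is large in terms of $\eta$. This has the shape of Mordell's bound $O_d(p^{1-1/d})$ [M], without the factor depending on $d$.

### Small weight codewords

Let $\chi_\ell$ be the indicator function of a line $\ell$. A *codeword* is an $\mathbb F_p$-linear combination of the $\chi_\ell$, and its *weight* $w$ is the size of its support.

Szőnyi and Weiner [SW] proved that the support is covered by $\lceil w/(p+1)\rceil$ lines if $p>17$ and $w<(p+1)\sqrt{p/2}$. For large $p$, explicit lists of codewords are known up to weight $5p-36$ [ASW].

**Theorem 3.** *Let $p$ be any odd prime and $c$ a codeword of weight $0<w\le2p^2/9$. Then its support is covered by $k<p/3$ lines, where*
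$$k(p+2-k)\le w.$$
*In particular, $k<3w/(2p)$. On each of these lines, away from the others, $c$ agrees with a rational function of degree less than $k$.*

The range is optimal up to the constant. The sum of the $p+1$ tangents of a conic has weight $(p+1)(p+2)/2$. Its support contains $p+1$ lines, so it cannot be covered by fewer.

### Colourings

Let $R$ be the red set and $\delta$ the number of unbalanced lines. In [BMSW] the colourings are classified for all $r$ when $p\ge19$ and $\delta\le\max\{3p+1,4p-22\}$. They are also classified, with suitable constants, when $r=O(\sqrt p)$ and $\delta=O(p^{3/2})$.

**Theorem 4.** *There is an absolute $\varepsilon>0$ with the following property. Let $p$ be large, $1\le r\le(p+1)/2$, and*
$$\delta\le\frac{\varepsilon p^2}{\min(r,\sqrt p)}.$$
*Then there is a set $L$ of $k\le3\delta/(2p)$ points such that one of these identities of integer-valued functions holds outside $L$:*

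1. *$1_R=\chi_{\ell_1}+\dots+\chi_{\ell_r}$ for $r$ distinct lines, any two of which therefore meet in $L$.*
2. *In suitable coordinates, $1_R=1_T+\sum\pm\chi_\ell$. The sum is over at most $4k^2$ distinct lines, each through a special direction of $T$, and these three directions belong to $L$.*

Conversely, for a colouring of either form, all lines missing $L$ have the same number of red points, with at most one exception.

If $r>\sqrt p$, then $k<r$, so the lines in case 1 are concurrent by the de Bruijn–Erdős theorem. In Erdős's original case $r=(p+1)/2$, every colouring with at most $\varepsilon p^{3/2}$ unbalanced lines is thus a small modification of the pencil colouring or of $T$.

## 2. Proof of Theorem 2

If $|\beta(f)|$ is close to $1$, then sums $\sum_if(X+b_i)$ often have large exponential sums. By Mordell's moment count, this confines the power sums of the $b_i$ to a small set. We show that too many split polynomials would then satisfy one differential equation.

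The first lemma adapts the interpolation and solution-counting method for multiplicity codes of Kopparty [K] and of Kalev and Ta-Shma [KT]. Given $n$, write
$$J_\alpha U=\big(U(\alpha),U'(\alpha),\dots,U^{(n-1)}(\alpha)\big).$$

**Lemma 5.** *Let $n,s,H$ be positive integers with $n,s<p$ and $H\le p$. Let $\mathcal L\subseteq\mathbb F_p^n$ satisfy $|\mathcal L|\le(H/30)^n$. Then at most $p^{3n+5}$ polynomials $U\in\mathbb F_p[X]$ of degree at most $s$ have $J_\alpha U\in\mathcal L$ for at least $sH/n$ values $\alpha\in\mathbb F_p$.*

*Proof.* **Interpolation.** For $v\in\mathcal L$ put $u_v(t)=\sum_{j<n}v_jt^j/j!$. Give $t$ weight $1$, and give a new variable $E_j$ weight $n-j$, for $0\le j<n$. We seek a nonzero $Q\in\mathbb F_p[Y_0,\dots,Y_{n-1}]$, of degree less than $H$ in each variable, such that for every $v\in\mathcal L$ the polynomial
$$Q\big(u_v+E_0,\ u_v'+E_1,\ \dots,\ u_v^{(n-1)}+E_{n-1}\big)$$
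contains no monomial of weight less than $n^2$.

Put $z=e^{-1/n}$. Since $1-e^{-x}\ge x/2$ on $[0,1]$, the number of such monomials is at most
$$\frac{z^{-n^2}}{1-z}\prod_{j=1}^n\frac1{1-z^j}\le e^n\cdot2n\cdot\frac{(2n)^n}{n!}\le(4e^2)^n<30^n.$$
We have fewer than $H^n$ homogeneous linear conditions on $H^n$ coefficients, so $Q$ exists.

Write $Q[U]=Q(U,U',\dots,U^{(n-1)})$. If $J_\alpha U=v\in\mathcal L$, then $t^{n-j}$ divides $U^{(j)}(\alpha+t)-u_v^{(j)}(t)$. Hence $Q[U]$ vanishes to order at least $n^2$ at $\alpha$. For $U$ as in the statement, this gives at least $snH$ zeros with multiplicity. As $\deg Q[U]\le sn(H-1)$, we conclude that $Q[U]=0$.

**Counting solutions.** Put $Q_0=Q$. While $Q_i$ is nonconstant, let $Q_{i+1}$ be its partial derivative with respect to the variable of highest index occurring in it. All individual degrees are less than $p$, so every $Q_i$ is nonzero. The sequence reaches a nonzero constant in fewer than $p^2$ steps.

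Given a solution $U$, choose $i$ with $Q_i[U]=0$ and $Q_{i+1}[U]\neq0$. The latter polynomial has degree less than $p^3$, so it is nonzero at some $\xi\in\mathbb F_{p^3}$. Let $Y_j$ be the highest variable in $Q_i$. Differentiating $Q_i[U]=0$ a total of $m\ge1$ times gives
$$Q_{i+1}[U]\,U^{(j+m)}+W_m\big(U,\dots,U^{(j+m-1)}\big)=0,$$
where the polynomial $W_m$ depends only on $Q_i$ and $m$.

Thus $(i,\xi,J_\xi U)$ determines all derivatives of $U$ at $\xi$. Since $\deg U<p$, it determines $U$. There are at most $p^2\cdot p^3\cdot p^{3n}$ such triples. ∎

**Lemma 6** (Mordell). *For $1\le d<p$ and $\lambda>0$, at most $p\,d!\,\lambda^{-2d}$ polynomials $g$ of degree at most $d$ have $|\beta(g)|\ge\lambda$.*

*Proof.* By orthogonality, $\sum_g|\beta(g)|^{2d}$ is $p^{1-d}$ times the number of pairs $x,y\in\mathbb F_p^d$ with equal power sums of orders $1,\dots,d$. By Newton's identities, $y$ is then a permutation of $x$. So the sum is at most $p\,d!$. ∎

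*Proof of Theorem 2.* If $d\le p^{1/3}$, Weil's bound gives $|\beta(f)|\le p^{-1/6}$, which suffices. Assume $d>p^{1/3}$, and put
$$Z=\frac pd,\qquad K=\Big\lceil\frac{24\log p}{\log Z}\Big\rceil,\qquad s=Kd,\qquad n=d+1,\qquad\gamma=Z^{-1/6}.$$
Since $Z\ge\log^2p$ and $p$ is large,
$$K\le\frac{25\log p}{\log Z}\le\frac{\sqrt Z}{2000},\qquad \frac sp\le\frac1{2000\sqrt Z}.\tag{1}$$
By the first inequality, it suffices to prove $|\beta(f)|^s<\gamma$. Suppose instead that $|\beta(f)|^s\ge\gamma$.

For $b\in\mathbb F_p^s$ let $g_b(X)=\sum_if(X+b_i)$. Call $b$ *biased* if $|\beta(g_b)|\ge\gamma/2$. The average of $\beta(g_b)$ over $b$ is $\beta(f)^s$. Hence a uniformly random $b$ is biased with probability at least $\gamma/2$.

Taylor's formula gives
$$g_b=sf+\sum_{j=1}^d\Big(\sum_ib_i^j\Big)\frac{f^{(j)}}{j!}.$$
The polynomials $f^{(j)}$ have degrees exactly $d-j$, so they are linearly independent. Therefore $g_b$ determines the first $d$ power sums of $b$, and hence its elementary symmetric functions $\sigma_1(b),\dots,\sigma_d(b)$. Define
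$$\mathcal L=\big\{a\cdot(1,\,1!\,\sigma_1(b),\dots,d!\,\sigma_d(b)):a\in\mathbb F_p,\ b\text{ biased}\big\}.$$
By Lemma 6, and because $2^n\ge p^2$,
$$|\mathcal L|\le p^2(4d/\gamma^2)^d\le(8d/\gamma^2)^n.$$
So Lemma 5 applies with $H=\lceil240d/\gamma^2\rceil\le241pZ^{-2/3}\le p$. By (1),
$$sH/n\le KH\le\gamma p/8.\tag{2}$$

Now choose $a_1,\dots,a_s\in\mathbb F_p$ independently and uniformly, and let $U=\prod_i(X-a_i)$. Fix $\alpha\in\mathbb F_p$. The vector $b$ with $b_i=(\alpha-a_i)^{p-2}$ is uniform in $\mathbb F_p^s$. If no $a_i$ equals $\alpha$, then
$$U(\alpha+t)=U(\alpha)\prod_i(1+b_it).$$
Consequently
$$\Pr(J_\alpha U\in\mathcal L)\ge\gamma/2-s/p\ge\gamma/4.$$
Averaging over $\alpha$ shows that, with probability at least $\gamma/8$, we have $J_\alpha U\in\mathcal L$ for at least $\gamma p/8$ values of $\alpha$.

By (2) and Lemma 5, at most $p^{3d+8}$ polynomials have this property. Each occurs with probability at most $s!/p^s\le Z^{-s/2}\le p^{-12d}$. Hence $\gamma/8\le p^{8-9d}$. This is false, since $\gamma\ge p^{-1/6}$ and $d>p^{1/3}$. ∎

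## 3. Proof of Theorem 1

By (KS1) and (GKS), $k>p^{1/3}$. For each special direction choose a linear form $\theta$ defining it, and put
$$n_\theta(t)=|S\cap\{\theta=t\}|,\qquad V_\theta=\frac1p\sum_t(n_\theta(t)-r)^2.$$
Counting pairs of points gives $\sum_\ell|S\cap\ell|^2=|S|(|S|+p)$, summed over all affine lines. Therefore
$$\sum_{\theta\text{ special}}V_\theta=r(p-r)\le p^2/4.\tag{3}$$
As in [GKS], we bound each term from below.

By (KS2), $n_\theta$ agrees modulo $p$ with a polynomial $f_\theta$ of degree at most $k-2$. If $f_\theta$ were constant, the nonconstant function $n_\theta$ would take only the values $0$ and $p$, and $S$ would be a union of parallel lines. So $f_\theta$ is nonconstant. Moreover,
$$1-|\beta(f_\theta)|\le\frac1p\sum_t\Big(1-\cos\frac{2\pi(n_\theta(t)-r)}p\Big)\le\frac{2\pi^2V_\theta}{p^2}.$$

Suppose that $k\le p/\log^2p$. Theorem 2 gives $|\beta(f_\theta)|\le e^{-x}$, where
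$$x=\frac{\log^2(p/k)}{150k\log p}\le1.$$
Thus $V_\theta\ge p^2x/(4\pi^2)$, and (3) yields
$$r(p-r)\ge\frac{p^2\log^2(p/k)}{600\pi^2\log p}.\tag{4}$$
It follows that $\log^2(p/k)\le150\pi^2\log p<1600\log p$. This proves the first assertion, which is immediate if $k>p/\log^2p$.

Now let $r\le p/\log^2p$. For large $p$, (4) is incompatible with $k\le p/\log^2p$, so $k>p/\log^2p$. We finish with a standard cyclotomic norm estimate.

Fix a special $\theta$, and let $d=\deg f_\theta$ and $\zeta=e_p(1)$. The algebraic integer
$$A=\sum_{t=0}^{p-1}n_\theta(t)\zeta^t=\sum_{j=0}^{p-1}(\zeta-1)^j\sum_{t=0}^{p-1}n_\theta(t)\binom tj$$
is nonzero, because $n_\theta$ is nonconstant. A polynomial of degree less than $p-1$ sums to zero over $\mathbb F_p$, so the inner sum is divisible by $p$ whenever $j<p-1-d$. As $(\zeta-1)^{p-1}$ divides $p$, we see that $(\zeta-1)^{p-1-d}$ divides $A$. The norm of $A$ therefore has absolute value at least $p^{p-1-d}$.

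By Parseval's identity, the squared absolute values of the $p-1$ conjugates of $A$ sum to $p^2V_\theta$. The AM–GM inequality gives
$$V_\theta\ge(p-1)p^{-2d/(p-1)}\ge(p-1)p^{-2k/(p-1)}.$$
Insert this in (3) and use $p-r\le p-1$. We obtain
$$p^{2k/(p-1)}\ge\frac kr>\frac p{r\log^2p}.$$
Taking logarithms proves the second assertion. ∎

## 4. Proof of Theorem 3

Fix a coordinate vector for each point of $\mathrm{PG}(2,p)$. Forms have coefficients in $\mathbb F_p$. A nonempty point set $\Gamma$ *carries a relation of degree $\tau$* if there are nonzero $\lambda_P\in\mathbb F_p$ such that $\sum_{P\in\Gamma}\lambda_Pg(P)=0$ for all forms $g$ of degree $\tau$.

A binary form of degree $p-1$ sums to zero over $\mathbb F_p^2$, and hence over the projective line. So every codeword $c$ satisfies
$$\sum_Pc(P)g(P)=0\qquad\text{for all forms $g$ of degree }p-1.\tag{5}$$

The next lemma is a Cayley–Bacharach bound of the kind proved by Ellia and Peskine [EP].

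**Lemma 7.** *Let $\Gamma$ carry a relation of degree $\tau\ge0$. Let $e$ be the least degree of a nonzero form vanishing on $\Gamma$, and put $a=\min(e,\lfloor(\tau+2)/2\rfloor)$. Then $|\Gamma|\ge a(\tau+3-a)$.*

*Proof.* We claim that the forms of degree $\tau+1-a$ vanishing on $\Gamma$ make up a space of dimension at most $\binom{\tau+3-2a}2$. If $a<e$, this space is zero, since $\tau+1-a\le a$.

If $a=e$, let $Q\ne0$ have degree $e$ and vanish on $\Gamma$. It suffices to show that $Q$ divides every form $B$ in the space. Suppose not. Then $D=\gcd(Q,B)$ has degree $h<e$, so $D(P)\ne0$ for some $P\in\Gamma$. The points of $\Gamma$ off the curve $D=0$ are common zeros of the coprime forms $Q/D$ and $B/D$.

The common zeros of two coprime forms of degrees $d_1,d_2$ impose independent conditions on forms of every degree at least $d_1+d_2-2$; see [EGH]. Here $d_1+d_2-2=\tau-1-2h$. So some form $G$ of degree $\tau-h$ vanishes at all these points except $P$. The form $DG$ contradicts the relation, and the claim follows.

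The evaluations on $\Gamma$ of forms of degrees $a-1$ and $\tau+1-a$ are orthogonal under the nondegenerate pairing $\sum_P\lambda_Pu_Pv_P$. Adding the dimensions of these two spaces gives
$$|\Gamma|\ge\binom{a+1}2+\binom{\tau+3-a}2-\binom{\tau+3-2a}2=a(\tau+3-a).\qquad∎$$

**Lemma 8** (Stöhr–Voloch [SV]). *A form $G$ of degree $0<e<p$ with no linear factor over $\mathbb F_p$ has at most $e(e+p-1)/2$ zeros in $\mathrm{PG}(2,p)$.*

*Proof.* We recall the argument. The bound is superadditive in $e$, so assume $G$ is irreducible over $\mathbb F_p$. If it is not absolutely irreducible, its rational points lie on two conjugate components, and there are at most $e^2/4$ of them.

Otherwise put $G^*=\sum_iX_i^p\,\partial G/\partial X_i$. It vanishes at each rational point of the curve $G=0$. At a smooth point, choose standard affine coordinates in which the curve is locally $y=y(x)$. Along the curve, $G^*$ is then a unit times $(x^p-x)y'-(y^p-y)$, whose derivative is $(x^p-x)y''$. So the two curves meet with multiplicity at least $2$ at each smooth rational point. The same is automatic at singular rational points.

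If $G$ divided $G^*$, then $y''$ would vanish identically. A tangent would meet the curve with multiplicity at least $p>e$, which is impossible. Bézout's theorem now gives the bound. ∎

*Proof of the covering assertion in Theorem 3.* Let $\Gamma$ be the support of $c$. Let $Q$ be a nonzero form of least degree $k$ vanishing on $\Gamma$. By (5), Lemma 7 applies with $\tau=p-1$. Since $a(p+2-a)>2p^2/9$ for $p/3\le a\le(p+1)/2$, we get $k<p/3$ and $k(p+2-k)\le w$.

Write $Q=\Lambda G$, where $\Lambda$ is a product of linear forms and $G$ has degree $e$ and no linear factor. Suppose $e>0$, and put
$$\Gamma_1=\{P\in\Gamma:\Lambda(P)\ne0\}.$$
By minimality of $k$, this set is nonempty, and $e$ is the least degree of a nonzero form vanishing on it. The coefficients $c(P)\Lambda(P)$ give it a relation of degree $p-1-k+e$. As $e+k\le p+1$, Lemmas 7 and 8 give
$$e(p+2-k)\le|\Gamma_1|\le e(e+p-1)/2.$$
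Hence $p+5\le2k+e\le3k$, a contradiction. So $Q$ is a product of $k$ linear forms. ∎

The last assertion of Theorem 3 is part (a) of the next lemma.

**Lemma 9.** *Let $c$ be a codeword supported on distinct lines $\ell_1,\dots,\ell_k$, where $k\le p/2$.*

*(a) On $\ell_i$, away from the other lines, $c$ agrees with a rational function $\varphi_i$ of degree less than $k$. A pole can occur only where $m\ge3$ of the lines meet, and it has order at most $m-2$.*

*(b) Call $\ell_i$ active if $\varphi_i$ is nonconstant. Then $c'=c-\sum_{\ell_i\text{ inactive}}\varphi_i\chi_{\ell_i}$ is supported on the active lines.*

*(c) If there are between one and three active lines, then there are exactly three, and they are concurrent. Each of their functions $\varphi_i$ has just one pole, a simple pole at the common point.*

*Proof.* (a) Let $\Lambda$ be the product of the equations of the other lines. By (5), the vector $(c(P)\Lambda(P))_{P\in\ell_i}$ is orthogonal to all binary forms of degree $p-k$. The orthogonal complement of those forms has dimension $k$. It contains the forms of degree $k-1$, and so consists of them.

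Thus $c\Lambda$ agrees on $\ell_i$ with a form $A$ of degree $k-1$. Take $\varphi_i=A/\Lambda$. Where $m\ge2$ lines meet, $\Lambda$ vanishes to order $m-1$ on $\ell_i$, and $A$ also vanishes.

(b) Each point in the support of $c'$ lies on an active line or on two of the lines. Suppose $c'(P)\ne0$ and $P$ is on no active line. Then the lines $\ell_i$ missing $P$ cover the rest of the support. Multiply their equations by a power of a linear form not vanishing at $P$, to reach degree $p-1$. The resulting form contradicts (5).

(c) Apply (a) to $c'$ and the active lines. The resulting rational functions have degree at most $1$. They agree with the $\varphi_i$ at $p+2-k>k$ points or more, so they equal the $\varphi_i$. Being nonconstant, they have poles, and the assertion follows from (a). ∎

## 5. Proof of Theorem 4

Fix a sufficiently small $\varepsilon$, and let $p$ be large. Put $u(\ell)=|R\cap\ell|-r$. Modulo $p$, this is a codeword of the dual plane of weight at most $\delta$. (Constant functions are codewords.)

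Theorem 3 gives a set $L$ of $k\le3\delta/(2p)$ points such that $u\equiv0\pmod p$ on lines missing $L$. Take $L=\emptyset$ if the codeword is zero. Note that
$$k\min(r,\sqrt p)\le2\varepsilon p.$$

Call the points of $L$ *centres*. A line is *private* if it contains exactly one centre, and is a *join* if it contains more. Each centre $P$ lies on at least $p+2-k$ private lines. On these, $u$ agrees modulo $p$ with a rational function $\varphi_P$ of degree less than $k$. Call $P$ *active* if $\varphi_P$ is nonconstant.

We use two counting identities. With $N=p^2+p+1$ and $\mu=(p+1)|R|/N$,
$$\sum_\ell(|R\cap\ell|-\mu)^2=p|R|(1-|R|/N).\tag{6}$$
Next, let $F$ be an integer-valued function on points, and write $F(\ell)$ for its sum over $\ell$. Then $\sum_{\ell\ni x}F(\ell)=pF(x)+\sum_yF(y)$. So, for integers $\rho$ and $v(\ell)$,
$$F(\ell)=\rho+p\,v(\ell)\ \text{ for all }\ell\quad\Longrightarrow\quad F=\kappa+\sum_\ell v(\ell)\chi_\ell\ \text{ for some }\kappa\in\mathbb Z.\tag{7}$$

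### 5.1. The case $r\le\sqrt p$

At least half the lines are balanced, so (6) gives $(\mu-r)^2\le2\mu$. Hence $\mu\le4r$ and $|R|\le5rp$.

For a centre $P$, at most $p/4$ lines through $P$ have more than $20r$ red points other than $P$. So on at least $p/2$ private lines, $\varphi_P$ takes one of $20r+1$ values. If $P$ were active, this would give $p/2\le(20r+1)k\le42\varepsilon p$, which is false.

Thus $\varphi_P$ is constant and is represented by an integer $m_P$ with $|m_P|\le20r$. In particular, $\sum_P|m_P|\le p/4$.

Put $F=1_R-\sum_Pm_P1_{\{P\}}$. By Lemma 9(b), $F(\ell)=r+pv(\ell)$ with $v(\ell)\in\mathbb Z$. Since $-p/4\le F(\ell)\le5p/4+1$, we have $v(\ell)\in\{0,1\}$.

Let $t$ be the number of lines with $v=1$. Each has at least $3p/4$ red points. Any $\lceil p/2\rceil$ of them would cover at least $p^2/8>|R|$ red points, so $t<p/2$. Summing (7) over a line gives $r=\kappa(p+1)+t$. Therefore $\kappa=0$ and $t=r$, which is case 1.

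### 5.2. The case $r>\sqrt p$

Now $k\le2\varepsilon\sqrt p$. Every line missing $L$ is balanced, because $2\le r\le p-1$. Also $N|\mu-r|=|\sum_\ell u(\ell)|\le\delta(p+1)$, so (6) gives
$$\sum_\ell u(\ell)^2\le\big(\tfrac14+O(\varepsilon)\big)p^3.\tag{8}$$

We use Weil's bound for rational functions [W, MM]: if $\varphi$ has degree $1\le d<p$, then the sum of $e_p(\varphi)$ over the non-poles in $\mathbb P^1(\mathbb F_p)$ has absolute value at most $2d\sqrt p$. The squared distance from $x$ to $\mathbb Z$ has Fourier series
$$\|x\|^2=\frac1{12}+\sum_{h\ge1}\frac{(-1)^h\cos 2\pi hx}{\pi^2h^2}.$$
For an active centre $P$, apply Weil's bound to $h\varphi_P$ when $p\nmid h$, and bound the other terms trivially. Since $u^2\ge p^2\|u/p\|^2$, the private lines through $P$ contribute at least
$$p^2\big(p/12-O(k\sqrt p)\big)=\big(\tfrac1{12}-O(\varepsilon)\big)p^3$$
to (8). So at most three centres are active. By Lemma 9(c), either none is active, or there are three collinear active centres, each with $\varphi_P$ of degree $1$.

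Call an inactive centre $P$ *split* if its private lines do not all have the same number of red points. These numbers are congruent modulo $p$, so they are $0$ and $p$, or $1$ and $p+1$. Each private line through $P$ is then monochromatic apart from $P$, and both colours occur.

Let $r_0$ of these lines be red. Every line missing $P$ has between $r_0$ and $r_0+k$ red points, and has points of both colours outside $L$. Hence, if $P$ is split, then $r_0\le r$, no other centre is split, and no centre is active.

**No active centre.** If there is a split centre, let $F_0$ be the sum of $\chi_\ell$ over its $r_0$ red private lines. Otherwise put $F_0=0$ and $r_0=0$.

The line sums of $1_R-F_0$ equal $r-r_0$ on lines missing $L$. On the private lines through a centre $P$ they take a constant value, say $r-r_0+m_P$. Apply Lemma 9(b) and (7) to $1_R-F_0-\sum_Pm_P1_{\{P\}}$. Outside $L$ we obtain
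$$1_R=F_0+\kappa+\sum_{\ell\text{ a join}}v(\ell)\chi_\ell.$$

There are at most $k^2/2\le2\varepsilon^2p$ joins. A line missing $L$ has at least $(p+1)/2$ blue points, so one of them lies on no join. Evaluating there gives $\kappa=0$.

Since $r_0+k+k^2/2<p+1$, each join $\ell$ has a point outside $L$ that lies on no other join and at which $F_0=0$. Evaluating there gives $v(\ell)\in\{0,1\}$. So outside $L$, the function $1_R$ is a sum of distinct lines, all meeting $L$. Counting on a line missing $L$ shows that there are $r$ of them. This is case 1.

**Three active centres.** Choose affine coordinates in which the active centres $P_1,P_2,P_3$ are the directions of the lines $x=t$, $y=t$ and $x-y=t$. In each of these parallel classes, $T$ has the intersection numbers $0,\dots,p-1$, once each. It has $t$ points on $x=t$, has $p-1-t$ points on $y=t$, and has $(p-1)/2$ points on every line missing $P_1,P_2,P_3$.

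By Lemma 9(c), $\varphi_{P_1}$ is a nonconstant linear polynomial in $t$. After a substitution $(x,y)\mapsto(\lambda x+a,\lambda y)$, each private line $x=t$ has $t$ red affine points modulo $p$.

Put $D=1_R-1_T$ and $\rho=r-(p-1)/2$. The dual codeword $D(\ell)-\rho$ is supported on the same $k$ pencils, and only $P_2$ and $P_3$ could be active for it. By Lemma 9(c), neither is. So each private line $y=t$ has $b-t$ red affine points modulo $p$, for a constant $b$. Translate the coordinate $y$ so that $b=-1$, and define $T$ and $D$ in the new coordinates. The same argument shows that no centre is active for $D(\ell)-\rho$.

On private lines through $P_1$ or $P_2$, the sets $R$ and $T$ now have the same number of affine points modulo $p$. The numbers are equal, except possibly on the two lines $x=0$ and $y=p-1$, which miss $T$. Let $\mathcal E$ consist of these two lines and all joins, so that $|\mathcal E|\le k^2$.

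No centre is split. By Lemma 9(b), we can therefore choose integers $m_P$ such that $D-\sum_Pm_P1_{\{P\}}$ has line sums $\rho+pv(\ell)$, with $v$ supported on $\mathcal E$ and the lines through $P_3$. Apply (7), and absorb $\kappa$ into the coefficients of the lines through $P_3$. This gives
$$1_R-1_T=\sum_\ell v(\ell)\chi_\ell\qquad\text{outside }L.\tag{9}$$

Suppose a private line $\ell$ through $P_3$ has more than $k^2+1$ points in $T$ and more than $k^2+1$ outside $T$. It then has a point of each kind lying outside $L$ and on no line of $\mathcal E$. At these two points, (9) gives $v(\ell)\le0$ and $v(\ell)\ge0$, so $v(\ell)=0$. The support of $v$ therefore has at most $k^2+(2k^2+4)\le4k^2$ lines.

A line $\ell$ in this support has at most $5k^2<(p-1)/2$ points that lie in $L$ or on other lines of the support. At all its remaining points, $1_R-1_T=v(\ell)\ne0$. Thus $v(\ell)=\pm1$, and these remaining points are all in $T$ or all outside $T$. Hence $|\ell\cap T|\ne(p-1)/2$, and $\ell$ passes through $P_1$, $P_2$ or $P_3$. This is case 2. ∎

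## 6. What remains open

Theorem 1 does not give a bound $k\ge cp$ uniformly in $r$. Its constants have not been optimised, and it improves on (GKS) only for very large $p$.

For $r>\sqrt p$, Theorem 4 stops at $\varepsilon p^{3/2}$ unbalanced lines, although Theorem 3 confines these lines to few pencils up to $2p^2/9$. Non-collinear centres lead to rational functions with many poles, whereas the proof of Theorem 2 uses the translation invariance of a space of polynomials.
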